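\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb,fullpage,algorithm,algorithmic}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\opt}{\texttt{OPT}}
\newcommand{\lcs}{\mathrm{lcs}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\sval}{\widehat{\mathrm{val}}}
\newcommand{\str}{\mathrm{str}}
\newcommand{\on}{\mathrm{on}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\floatname{algorithm}{Procedure}

\title{Approximating the Ulam Median within $5/4+\epsilon$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the \emph{Ulam median} problem we are given $m$ permutations of $[n]$, and we seek a permutation whose total Ulam distance to them is as small as possible. Chakraborty, Das and Krauthgamer gave the first polynomial-time algorithm with approximation factor below $2$, and the best factor known so far is $1.968$. We give a randomized polynomial-time $(5/4+\epsilon)$-approximation, for every fixed $\epsilon>0$ and any number of inputs.

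The proof represents a near-optimal median by a binary tree, in such a way that aligning an input with the median takes only a constant number of decisions along each root-to-leaf path. An information-theoretic argument shows that $O(\log n)$ random inputs suffice to evaluate all such trees. For a sample of this size, the trees and their alignments are captured by a linear program of polynomial size, which we round at the loss of a factor $5/4$.
\end{abstract}

\section{Introduction}

A standard way to summarize a collection $S$ of points in a metric space is by a \emph{median}, a point $y$ of the space that minimizes $\sum_{x\in S}d(x,y)$. We consider this task for permutations of $[n]$ under the \emph{Ulam metric}, in which $d(x,y)$ is the least number of symbols that must be relocated to turn $x$ into $y$. The problem is a form of rank aggregation. It is also the analogue, for strings without repeated symbols, of the median string problem under edit distance.

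In any metric space, the best point of $S$ is a $2$-approximate median. Chakraborty, Das and Krauthgamer~\cite{CDK21} showed that for the Ulam metric one can achieve $2-\delta$ in polynomial time, for a tiny constant $\delta>0$. They later obtained the factor $1.999$ by reconstructing a median from five inputs~\cite{CDK23}, and Jaiswal, Kumar and Yadav~\cite{JKY25} achieved a factor below $2$ in near-linear time. The best factor to date is $1.968$, due to Carmel, Das and Nguyen~\cite{CDN26}.

More is known when the number $m$ of inputs is a constant. A dynamic program of~\cite{CDK21} is exact for $m=3$, and in general gives a $3/2$-approximation in time $O(2^{m+1}n^{m+1})$. A sharper analysis gives a factor below $3/2$ for each fixed $m$, and $5/4$ for $m=4$~\cite{ACC26}. On the negative side, the problem is NP-hard~\cite{FGHK25}, and it is NP-hard to approximate within $35/34-\epsilon$ even for $m=4$~\cite{ACC26}. This separates it from the median under Kendall's tau distance, which has a PTAS~\cite{KS07}.

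Our main result lowers the approximation factor from $1.968$ to $5/4+\epsilon$. Up to $\epsilon$, it achieves for every number of inputs the factor that was known for four.

\begin{theorem}\label{thm:main}
For every fixed $\epsilon\in(0,1]$ there are a constant $c$ and a randomized algorithm that, given $m$ permutations of $[n]$, runs in time $O(m^2n\log n+mn^{c})$ and outputs a $(5/4+\epsilon)$-approximate Ulam median with probability at least $1-1/n$.
\end{theorem}

The exponent $c$ is very large (a tower of constant height in $1/\epsilon$). The improvement over earlier work is thus in the approximation factor, and not in the running time.

We derive Theorem~\ref{thm:main} from a result with additive error for a slightly more general problem. Suppose that every letter of an alphabet has one of $n$ colors, and call a string \emph{colorful} if no two of its positions have the same color. In the \emph{colored median} problem, the input is a list $S$ of $m$ colorful strings, and the goal is to find a colorful string $y$ that minimizes
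\[
\cost(y):=n-\frac1m\sum_{x\in S}\lcs(x,y),
\]
where $\lcs$ is the length of a longest common subsequence.

\begin{theorem}\label{thm:colored}
For every fixed integer $k\ge2$ there are a constant $c$ and a randomized algorithm for the colored median problem that runs in time $O(mn^{c})$ and outputs a colorful string $y$ such that, for every colorful string $z$,
\[
\E[\cost(y)]\le \tfrac54\,\cost(z)+5n/k .
\]
\end{theorem}

Theorem~\ref{thm:colored}, proved in Section~\ref{sec:high}, already handles Ulam instances whose optimal objective value is $\Omega(mn)$. Section~\ref{sec:general} reduces the general case to it.

\subsection{Technical Overview}

\paragraph*{Representing the median by a tree.}
A constant number of random inputs, called \emph{references}, together align almost every letter of the median that is often aligned. Hence some subsequence of an interleaving of the references is nearly optimal. Building a median out of a few inputs is also the approach of~\cite{CDK23,JKY25,CDN26}. Here, however, the references only supply the letters, and all the inputs take part in arranging them.

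We describe an interleaving by recursively cutting the references into a left part and a right part. To align an input $x$, we cut $x$ as well and discard the letters that fall on the wrong side. If some way of cutting $x$ discards few letters, we use a default one. Otherwise we must make a decision, but then a constant fraction of the letters is discarded, so decisions are rare. This dichotomy comes from the work of Saks and Seshadhri~\cite{SS17} on estimating the longest increasing subsequence. We need two further facts. First, the default cuts lose little in total over all $\Theta(\log n)$ levels. Second, each node needs only constantly many candidate cuts of the references, and these can be computed in advance. The resulting trees, called \emph{layouts}, have only polynomially many possible root-to-leaf paths.

\paragraph*{A logarithmic sample suffices.}
There are exponentially many layouts, so a union bound does not show that a small sample evaluates them all correctly. Instead we bound their Rademacher complexity by an entropy argument. We follow a random root-to-leaf path and reveal, level by level, the decisions of several sampled inputs. Given these, the decisions of one more input carry almost no information about the rest of the path. Its alignment can therefore be imitated from the top down without knowing its Rademacher sign. The argument is in the spirit of correlation rounding~\cite{BRS11,RT12}, and the quantity it controls is a directed information in the sense of Massey~\cite{Mas90}.

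\paragraph*{Avoiding repeated symbols.}
With $O(\log n)$ inputs, each making $O(1)$ decisions per path, the tree of all partial solutions has polynomial size. The remaining difficulty is that a symbol may be used more than once, which is also the source of the factor $3/2$ in~\cite{CDK21}. We write a linear program that requires each color to be used at most once in expectation, conditioned on any node of this tree, and we round it from the top down. Such programs and their rounding go back to Garg, Konjevod and Ravi~\cite{GKR00}; see~\cite{BLR25} for a general treatment over dynamic programs. As in~\cite{CDK21}, we then keep the best occurrence of each symbol. The factor $5/4$ arises because two independent events whose probabilities sum to at most $1$ occur together with probability at most $1/4$.

\paragraph*{Removing the additive error.}
Let $D$ be the average distance from an optimal median to the inputs. All but $O_\epsilon(D)$ symbols lie, in almost every input, in a neighborhood that is nearly sorted at every scale. (Similar conditions are used in monotonicity testing, e.g.,~\cite{ACCL07}.) We fix the order of these symbols. Placing the other symbols in the gaps between them is a colored median problem with $O_\epsilon(D)$ colors.

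\subsection{Conclusion}

The best factor achievable for the Ulam median in randomized polynomial time lies between $35/34$ and $5/4+\epsilon$, unless $\mathrm{NP}\subseteq\mathrm{BPP}$. The factor $5/4$ enters our proof only in the rounding step (Lemma~\ref{lem:round}), so a stronger relaxation is a natural way to narrow the gap. It would also be interesting to find a deterministic algorithm, or one whose exponent does not depend on $\epsilon$. Our arguments use that a letter occurs at most once in each input, and they do not address the median of general strings.

\section{Preliminaries}

\textbf{Notations:} The input $S$ is a list and may contain repetitions. We write $\E_x$ and $\Pr_x$ for a uniformly random entry $x$ of $S$. For permutations $x,y$ of $[n]$ we have $d(x,y)=n-\lcs(x,y)$. Let $\opt$ be the minimum of $\sum_{x\in S}d(x,y)$ over all permutations $y$. A permutation is an \emph{$\alpha$-approximate median} if its total distance to $S$ is at most $\alpha\cdot\opt$. Ties are always broken by a fixed rule.

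\paragraph*{Basics of information theory and sampling.}
Entropy $H$ and Kullback--Leibler divergence $\mathrm{KL}$ use natural logarithms. We use the chain rule, the fact that conditioning does not increase entropy, and the following two standard results.

\begin{proposition}[Pinsker's inequality, see~\cite{CT06}]\label{prop:pinsker}
For distributions $\mu,\nu$ on a finite set and any event $E$, we have $|\mu(E)-\nu(E)|\le\sqrt{\mathrm{KL}(\mu\|\nu)/2}$.
\end{proposition}

\begin{proposition}[Symmetrization, see {\cite[Lemma 26.2]{SB14}}]\label{prop:sym}
Let $\mathcal H$ be a finite family of real functions on $S$. Let $x_1,\dots,x_K\in S$ and $\sigma_1,\dots,\sigma_K\in\{-1,1\}$ be uniform and independent. Then
\[
\E\max_{f\in\mathcal H}\Big(\frac1K\sum_i f(x_i)-\E_xf(x)\Big)\le 2\,\E\max_{f\in\mathcal H}\frac1K\sum_i\sigma_if(x_i).
\]
\end{proposition}

\section{Approximation with Additive Error (the High Regime)}\label{sec:high}

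In this section we prove Theorem~\ref{thm:colored}. We first describe the algorithm and bound its running time, and then analyze it in three steps. Throughout, we use the constants
\[
L=k^3,\qquad R=2^{L+5}k^2,\qquad M=(kR^2+1)^k,\qquad \Lambda=(R^2+1)^{R^2}.
\]

\paragraph*{References and tracks.}
Draw \emph{references} $r_1,\dots,r_k$ from $S$, uniformly and independently. A \emph{copy} is a pair $(i,j)$ where $j$ is a position in $r_i$. It carries the letter $r_i(j)$ and the color of that letter. Let $U$ be the set of all copies and let $N=|U|\le kn$. We identify $r_i$ with the ordered set of its copies. (If $N=0$, we output the empty string and regard it as the only layout, of value $0$.)

For $x\in S$ and $a\in U$, let $\pi_x(a)$ be the position in $x$ of the letter of $a$, if this letter occurs in $x$. For each reference, repeat the following $k^2$ times: remove from its remaining copies a largest set on which $\pi_x$ is defined and increasing. The $L$ disjoint sets so obtained, some of which may be empty, are the \emph{tracks} of $x$. Let $U_x$ be their union. Since each reference has length at most $n$, the greedy choice ensures that
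\begin{equation}\label{eq:tracks}
\text{every subset of $r_i\setminus U_x$ on which $\pi_x$ is defined and increasing has size at most $n/k^2$.}
\end{equation}
A set $A\subseteq U_x$ is \emph{regular} if it meets each track of $x$ in a set of consecutive elements of that track.

Given $P\subseteq U$ and a threshold $\theta\in\{0,\dots,n\}$, call $a\in U_x$ \emph{misplaced by $(P,\theta)$} if either $a\in P$ and $\pi_x(a)>\theta$, or $a\notin P$ and $\pi_x(a)\le\theta$. For $A\subseteq U_x$, define
\[
V_x(A,P):=\min_\theta\,|\{a\in A: a\text{ is misplaced by }(P,\theta)\}|.
\]

\paragraph*{Boxes and cuts.}
A \emph{box} is a set $Q\subseteq U$ that meets each reference in an interval, possibly empty. Let $\ell=|Q|\ge2$. A \emph{cut} of $Q$ is a set $P\subseteq Q$ that consists of a prefix of each of these intervals and has $\ell/4\le|P|\le3\ell/4$. Its two \emph{sides}, $P$ and $Q\setminus P$, are again boxes.

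Let $A\subseteq Q$ be regular for $x$. A track $s$ of $x$ is \emph{thin} on a side $Q'$ if $s\cap A\ne\emptyset$ and $|s\cap A\cap Q'|\le\ell/R$. The set $A$ is \emph{calm} for $(Q,P)$ if $V_x(A,P)\le\ell/R$ and no track is thin on either side. In particular, the empty set is calm. Define
\[
\Phi_x(Q,P):=\max\{V_x(A,P): A\subseteq Q\text{ is regular for $x$ and calm for }(Q,P)\}.
\]
The \emph{type} of a cut $P$ is the vector $\big(\lfloor kR^2|P\cap r_i|/\ell\rfloor\big)_{i\in[k]}$. There are at most $M$ types, and two cuts of the same type differ in at most $\ell/R^2$ copies. For each type that occurs, select one cut of that type minimizing $\E_x\Phi_x(Q,P)$. The selected cuts are the \emph{admissible} cuts of $Q$.

\paragraph*{Layouts and runs.}
A \emph{layout} $Y$ is a binary tree of boxes with root $U$. Every box $Q$ with $|Q|\ge2$ has left child $P$ and right child $Q\setminus P$, for some admissible cut $P$. Every leaf is a single copy and is marked \emph{on} or \emph{off}. The letters of the on-leaves, read from left to right, form the string $\str(Y)$. We call $Y$ colorful if $\str(Y)$ is colorful.

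A \emph{run} of $x$ on $Y$ assigns to every node a regular set of \emph{alive} copies, starting with $U_x$ at the root. At a box $Q$ of size $\ell\ge2$, with cut $P$ and alive set $A$, the first applicable rule below is used.
\begin{enumerate}
\item If $A$ is calm, take the least $\theta$ that attains $V_x(A,P)$, and discard the copies misplaced by $(P,\theta)$.
\item If fewer than $R^2$ decisions were made at proper ancestors of $Q$, make a \emph{decision}, as follows. Let $\theta_1<\theta_2<\cdots$ be the distinct values of $\pi_x$ on $A$, and let $g=\lceil\ell/R^2\rceil$. Pick any $\theta$ from the \emph{menu} $\{0,\theta_g,\theta_{2g},\dots\}$, and discard the copies misplaced by $(P,\theta)$. In addition, for each track that is thin on a side (with respect to $A$), discard its copies on that side.
\item Otherwise, discard all of $A$.
\end{enumerate}
Each remaining copy is alive in the child that contains it. All three rules preserve regularity. The only freedom in a run is in its decisions, and the rules do not depend on the marks.

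The \emph{score} of a run is the number of on-leaves whose copy is alive. Let $\val_x(Y)$ be the largest score of a run of $x$ on $Y$. At every node, the copies that are alive in the left child have smaller $\pi_x$-values than those alive in the right child. Hence
\begin{equation}\label{eq:sound}
\val_x(Y)\le\lcs(x,\str(Y)).
\end{equation}

A \emph{route} is a root-to-leaf path of some layout, together with the cuts along it and the mark of its leaf. A route has at most $\tau:=\lceil\log_{4/3}N\rceil$ internal nodes, so the number of routes is at most $\Gamma:=4(2M)^\tau$. Every menu has at most $R^2+1$ entries. Whether a decision is made, and from which menu, is determined by the path so far, the current cut and the earlier decisions. Therefore, along a fixed route, a given input has at most $\Lambda$ possible sequences of decisions. Set
\[
q_0=\lceil\ln\Gamma\rceil,\qquad K=\big\lceil q_0\exp\big(8k^4(1+\ln(2\Lambda))\big)\big\rceil .
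\]

\paragraph*{The linear program.}
Draw a fresh sample $x_1,\dots,x_K$ from $S$, uniformly and independently, and let $\sval(Y)=\frac1K\sum_i\val_{x_i}(Y)$. Note that the admissible cuts are defined from all of $S$, so the family of layouts does not depend on this sample.

A \emph{state} $h$ records a path from the root of a layout, together with the decisions made along it by $K$ runs, one for each $x_i$. It determines a current box and $K$ alive sets. If the box has at least two copies, a \emph{move} at $h$ consists of an admissible cut and a menu entry for every run that has to make a decision. Such a move leads to two child states. If the box is a single copy, then $h$ is a \emph{leaf state}, its moves are on and off, and its \emph{weight} $w(h)$ is the fraction of the $K$ runs in which the copy is alive. Different records are different states, so the states and moves form a tree, whose root we denote by $h_0$. Let $E_u(h,\mu)$ be the set of leaf states of color $u$ below the move $\mu$ at a non-leaf state $h$.

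The program has a variable $\lambda(h,\mu)\ge0$ for every state $h$ and move $\mu$ at $h$. It maximizes $\sum_e w(e)\lambda(e,\on)$, where $e$ ranges over the leaf states, subject to
\begin{align}
\sum_\mu\lambda(h_0,\mu)&=1,\label{eq:lp1}\\
\sum_{\mu'}\lambda(h',\mu')&=\lambda(h,\mu)&&\text{for each child $h'$ of $(h,\mu)$},\label{eq:lp2}\\
\sum_{e\in E_u(h,\mu)}\lambda(e,\on)&\le\lambda(h,\mu)&&\text{for each color $u$, non-leaf state $h$ and move $\mu$}.\label{eq:lp3}
\end{align}
Denote its optimum by $\LP$. The whole algorithm is given in Procedure~\ref{alg:colored}.

\begin{algorithm}
\caption{\textsc{ColoredMedian}$(S,k)$}\label{alg:colored}
\begin{algorithmic}[1]
\STATE Draw the references. Compute the tracks of every input and the admissible cuts of every box.
\STATE Draw $x_1,\dots,x_K$, and find an optimal solution $\lambda$ of the linear program.
\STATE Start at $h_0$. At each state $h$ reached, pick a move $\mu$ with probability proportional to $\lambda(h,\mu)$, and continue independently in its two children, if any.
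\STATE For each color that has an on-leaf, keep one of largest weight and switch the others off. Let $\tilde Y$ be the resulting colorful layout.
\RETURN $\str(\tilde Y)$.
\end{algorithmic}
\end{algorithm}

\paragraph*{Running time analysis.}
There are $(N+1)^{O(k)}$ boxes and cuts, and each input has $(N+1)^{O(L)}$ regular sets. So Step~1 takes time $m$ times a polynomial in $n$, by enumeration. There are at most $\Gamma\Lambda^K$ states, each with at most $M(R^2+1)^K$ moves. For fixed $k$, the number $\Gamma$ is polynomial in $n$ and $K=O(\log(n+1))$. Hence the linear program has polynomial size, and the remaining steps take time polynomial in $n$.

\subsection{A near-optimal layout exists}

\begin{lemma}\label{lem:exists}
For every colorful string $z$, in expectation over the references,
\[
\E\Big[\max_{Y\text{ colorful}}\E_x\val_x(Y)\Big]\ge\E_x\lcs(x,z)-3n/k .
\]
\end{lemma}

We need two claims. The first says that decisions are rare. The second says that, for a calm set, the value of $V_x$ depends only on which tracks are present.

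\begin{claim}\label{clm:rare}
In every run, the boxes at which a decision is made have total size at most $2RN$. At most $4LN/R$ copies are discarded because of thin tracks, and at most $2N/R$ are discarded by Rule~3.
\end{claim}
\begin{proof}
A decision at a box $Q$ with $V_x(A,P)>|Q|/R$ discards more than $|Q|/R$ copies. No copy is discarded twice, so these boxes have total size at most $RN$.

At every other decision some track is thin. Whenever a track $s$ is thin on a side $Q'$ of a decision box $Q$, it has an alive copy in $Q$ and none in $Q'$. For fixed $s$, these children $Q'$ are therefore pairwise disjoint. Since $|Q|\le4|Q'|$, the sum of $|Q|$ over all such triples $(s,Q,Q')$ is at most $4LN\le RN$. This proves the first bound. It also proves the second, as each triple accounts for at most $|Q|/R$ discarded copies.

The boxes at which Rule~3 is used are pairwise disjoint, because the alive sets below them are empty and hence calm. Each copy in such a box lies in $R^2$ decision boxes. So their total size is at most $2RN/R^2$.
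\end{proof}

\begin{claim}\label{clm:local}
Let $W\subseteq U$ consist of a prefix of each reference, and suppose that $P=Q\cap W$ is a cut of the box $Q$. Let $A\subseteq Q$ be regular for $x$ and calm for $(Q,P)$, and let $\Sigma$ be the union of the tracks of $x$ that meet $A$. Then $V_x(A,P)=V_x(\Sigma,W)$.
\end{claim}
\begin{proof}
We have $V_x(A,P)=V_x(A,W)\le V_x(\Sigma,W)$. For the converse, let $\theta$ attain $V_x(A,W)\le|Q|/R$, and let $s$ be a track that meets $A$. Since $s$ is not thin, $s\cap A$ contains copies $a_1\in W$ and $a_2\notin W$ that are not misplaced by $(W,\theta)$. Every copy of $s$ before $a_1$ is in $W$ and has $\pi_x$-value below $\theta$. Every copy of $s$ after $a_2$ is outside $W$ and has $\pi_x$-value above $\theta$. So the misplaced copies of $s$ lie between $a_1$ and $a_2$, and by regularity they belong to $A$. Thus $(W,\theta)$ misplaces no copy of $\Sigma\setminus A$.
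\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:exists}]
For each $x\in S$, fix a longest common subsequence of $x$ and $z$, and let $T_x$ be its set of letters. Call a letter of $z$ \emph{covered} if it belongs to $T_{r_i}$ for some $i$. A letter that belongs to $T_x$ with probability $p$ is uncovered with probability $(1-p)^k$, and $p(1-p)^k\le1/k$. So, in expectation over the references and $x$, at most $n/k$ letters of $T_x$ are uncovered.

Now fix the references. For each covered letter, take the first $i$ for which it belongs to $T_{r_i}$, and mark its copy in $r_i$ on. Mark all other copies off. The on-copies have distinct colors, and those in one reference appear there in the same order as in $z$. Hence there is a linear order $\prec$ on $U$ that extends the order of every reference and orders the on-copies as $z$ does. Let $T'_x$ be the set of on-copies in $U_x$ whose letters are in $T_x$. The map $\pi_x$ is strictly increasing along $\prec$ on the on-copies with letters in $T_x$. So by~\eqref{eq:tracks}, at most $n/k$ covered letters of $T_x$ have no copy in $T'_x$. It now suffices to find a layout with these marks, and runs on it, that discard at most $n/k$ copies of $T'_x$ on average over $x$.

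\medskip\noindent\emph{The layout.}
We build it at random, from the top down. At a box $Q$ of size $\ell\ge2$, pick a uniformly random integer $j\in[\ell/4,3\ell/4]$. There are at least $\lfloor\ell/2\rfloor\ge\ell/3$ such integers. Let $P^*_Q$ be the cut formed by the first $j$ copies of $Q$ under $\prec$. Split $Q$ by the admissible cut $P_Q$ that has the same type as $P^*_Q$.

\medskip\noindent\emph{Losses under Rules 2 and 3.}
Suppose that $x$ makes a decision at $Q$, with alive set $A$. Since $\pi_x$ increases along $\prec$ on $T'_x$, there is a threshold $\theta^*$ such that $(P^*_Q,\theta^*)$ misplaces no copy of $T'_x\cap A$. Let the run pick the largest menu entry $\theta\le\theta^*$. If $a\in T'_x\cap A$ is misplaced by $(P_Q,\theta)$, then either $a$ lies in exactly one of $P_Q$ and $P^*_Q$, or $\theta<\pi_x(a)\le\theta^*$. There are at most $\ell/R^2$ copies of the first kind. As $\pi_x$ is injective on $T'_x$, there are at most $g-1\le\ell/R^2$ of the second kind. By Claim~\ref{clm:rare}, these losses add up to at most $4N/R$. Including thin tracks and Rule~3, at most $(4L+6)N/R$ copies of $T'_x$ are lost.

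\medskip\noindent\emph{Losses under Rule 1.}
At a box $Q$, this rule discards at most $\Phi_x(Q,P_Q)$ copies. By the definition of admissible cuts,
\begin{equation}\label{eq:adm}
\E_x\Phi_x(Q,P_Q)\le\E_x\Phi_x(Q,P^*_Q).
\end{equation}
Fix $x$. For each of the at most $2^L$ unions $\Sigma$ of tracks of $x$, and each $a\in U$, put
\[
v_\Sigma(a)=V_x(\Sigma,\{b\in U:b\preceq a\}).
\]
These numbers do not depend on the layout. If $a$ is the last copy of $P^*_Q$ under $\prec$, then Claim~\ref{clm:local} gives
\[
\Phi_x(Q,P^*_Q)\le\sum_\Sigma v_\Sigma(a)\cdot\mathbf 1\big[R\,v_\Sigma(a)\le|Q|\big].
\]
Given that $Q$ occurs in the layout, each $a\in Q$ is this last copy with probability at most $3/|Q|$. Summing over the internal nodes $Q$ of the random layout, we get
\[
\E\sum_Q\Phi_x(Q,P^*_Q)\le3\sum_\Sigma\sum_{a\in U}\E\sum_{\substack{Q\ni a\\|Q|\ge Rv_\Sigma(a)}}\frac{v_\Sigma(a)}{|Q|}\le3\cdot2^L\cdot N\cdot\frac4R .
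\]
The last step holds because the sizes of the boxes containing $a$ grow by a factor of at least $4/3$ from child to parent. By~\eqref{eq:adm}, the same quantity bounds the expected loss under Rule~1, averaged over $x$.

Altogether, for some layout the average loss is at most $(4L+6+12\cdot2^L)N/R\le2^{L+5}kn/R=n/k$.
\end{proof}

\subsection{A logarithmic sample suffices}

\begin{lemma}\label{lem:sample}
For any fixed references, in expectation over $x_1,\dots,x_K$,
\[
\E\max_Y\big(\sval(Y)-\E_x\val_x(Y)\big)\le n/k .
\]
\end{lemma}

Fix $x_1,\dots,x_K$, and let $\sigma\in\{-1,1\}^K$ be uniform. Let $Y_\sigma$ be a layout that maximizes $\sum_i\sigma_i\val_{x_i}(Y)$, and write $F_i=\val_{x_i}(Y_\sigma)$. By Proposition~\ref{prop:sym}, it is enough to prove
\begin{equation}\label{eq:rad}
\frac1K\sum_i\E[\sigma_iF_i]\le\frac n{2k}.
\end{equation}

For every $\sigma$ and $i$, fix a run of $x_i$ on $Y_\sigma$ with score $F_i$. Let $a\in U$ be uniform and independent of $\sigma$. We define the following functions of $(\sigma,a)$.
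\begin{itemize}
\item $G$ is the route of $Y_\sigma$ that ends at $a$. For $0\le j\le\tau$, let $G_j$ list the first $j$ boxes of this route with their cuts (all its boxes, if there are fewer than $j$). Note that $G_j$ does not reveal which side of the $j$-th cut contains $a$.
\item $Z^i_0=\sigma_i$. For $1\le j\le\tau$, let $Z^i_j$ be the decision of the run of $x_i$ at the $j$-th box of the route, or $\bot$ if there is no such decision.
\end{itemize}
Write $Z^i=(Z^i_0,\dots,Z^i_\tau)$ and $Z^B=(Z^i)_{i\in B}$ for $B\subseteq[K]$. Subscripts such as $<j$ restrict the levels. For $i\in B$, write $B-i$ for $B\setminus\{i\}$ and define
\begin{equation}\label{eq:kappa}
\kappa(i,B):=\sum_{j=0}^\tau H\big(Z^i_j\mid G_j,Z^{B-i}_{\le j},Z^i_{<j}\big)-H\big(Z^i\mid G,Z^{B-i}\big).
\end{equation}

\begin{claim}\label{clm:imitate}
For all $i\in B\subseteq[K]$, we have $\kappa(i,B)\ge0$ and $\E[\sigma_iF_i]\le N\sqrt{2\kappa(i,B)}$.
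\end{claim}
\begin{proof}
Let $p_j$ denote the conditional law of $Z^i_j$ given $(G_j,Z^{B-i}_{\le j},Z^i_{<j})$. In particular, $p_0$ is uniform on $\{-1,1\}$.

Given $\sigma$, we generate a second, random run of $x_i$ on the whole of $Y_\sigma$, without looking at $a$. First draw a fresh uniform sign $\tilde\sigma$. Then process the boxes from the top down. Consider a box $Q$ at level $j$, where the root has level $1$. The values of $G_j$ and $Z^{B-i}_{\le j}$ are the same for all $a\in Q$. Draw the decision at $Q$ from $p_j$, evaluated at these values, and with $Z^i_{<j}$ replaced by $\tilde\sigma$ and the new run's decisions above $Q$. The conditioning data determine whether a decision is due at $Q$ and what its menu is, so the outcome is legal. If the conditioning event has probability zero, continue in any legal way.

Let $\tilde Z^i$ consist of $\tilde\sigma$ and the decisions of the new run along the route to $a$. Let $\mu$ be the law of $(G,Z^{B-i},Z^i)$, and let $\nu$ be the law of $(G,Z^{B-i},\tilde Z^i)$. By construction,
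\[
\nu(g,\zeta,\xi)=\Pr[G=g,\,Z^{B-i}=\zeta]\cdot\prod_{j=0}^\tau p_j(\xi_j\mid g_j,\zeta_{\le j},\xi_{<j})
\]
on the support of $\mu$, and all the factors are positive there. Taking the $\mu$-expectation of $\ln(\mu/\nu)$ gives $\mathrm{KL}(\mu\|\nu)=\kappa(i,B)$. In particular, $\kappa(i,B)\ge0$.

A route and the decisions along it determine whether the leaf is on and alive. Let $E$ be the event that this happens and that the sign $\xi_0$ equals $1$. As $a$ is uniform,
\[
N\mu(E)=\E\big[\mathbf 1[\sigma_i=1]\,F_i\big]=\tfrac12\E[F_i]+\tfrac12\E[\sigma_iF_i].
\]
The new run has score at most $F_i$, and $\tilde\sigma$ is independent of $\sigma$. Therefore
\[
N\nu(E)\le\E\big[\mathbf 1[\tilde\sigma=1]\,F_i\big]=\tfrac12\E[F_i].
\]
So $\E[\sigma_iF_i]\le2N(\mu(E)-\nu(E))$, and Proposition~\ref{prop:pinsker} completes the proof.
\end{proof}

Let $\kappa_q$ be the average of $\kappa(i,B)$ over all $B\subseteq[K]$ of size $q$ and all $i\in B$.

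\begin{claim}\label{clm:entropy}
There is $q\in\{q_0+1,\dots,K\}$ with $\kappa_q\le1/(8k^4)$.
\end{claim}
\begin{proof}
Let $H_q$ be the average of $H(G,Z^B)$ over all $B$ of size $q$. There are at most $\Gamma$ routes, and given the route, each $Z^i$ takes at most $2\Lambda$ values. Hence $H_{q_0}/q_0\le1+\ln(2\Lambda)$.

Expand $H(Z^B_j\mid Z^B_{<j})$ by the chain rule over $i\in B$. Since further conditioning can only decrease each term,
\[
\sum_{j=0}^\tau\sum_{i\in B}H\big(Z^i_j\mid G_j,Z^{B-i}_{\le j},Z^i_{<j}\big)\le\sum_{j=0}^\tau H\big(Z^B_j\mid Z^B_{<j}\big)=H(Z^B)\le H(G,Z^B).
\]
So the sum in~\eqref{eq:kappa} is on average at most $H_q/q$. The subtracted term equals $H(G,Z^B)-H(G,Z^{B-i})$, whose average is $H_q-H_{q-1}$. Thus
\[
\kappa_q\le\frac{H_q}q-H_q+H_{q-1}=(q-1)\Big(\frac{H_{q-1}}{q-1}-\frac{H_q}q\Big).
\]
Dividing by $q-1$ and telescoping, we obtain
\[
\sum_{q=q_0+1}^K\frac{\kappa_q}{q-1}\le\frac{H_{q_0}}{q_0}\le1+\ln(2\Lambda).
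\]
The claim follows because $\sum_{q=q_0+1}^K\frac1{q-1}\ge\ln(K/q_0)\ge8k^4(1+\ln(2\Lambda))$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sample}]
Take $q$ from Claim~\ref{clm:entropy}. Average the bound of Claim~\ref{clm:imitate} over all $B$ of size $q$ and all $i\in B$, so that $i$ is uniform in $[K]$. By concavity of the square root, the left side of~\eqref{eq:rad} is at most $N\sqrt{2\kappa_q}\le kn/(2k^2)=n/(2k)$.
\end{proof}

\subsection{Rounding the linear program}

\begin{lemma}\label{lem:round}
Fix the references and the sample. Then $\LP\ge\sval(Y)$ for every colorful layout $Y$, and
\[
n-\E\big[\sval(\tilde Y)\big]\le\tfrac54\,(n-\LP).
\]
\end{lemma}
\begin{proof}
Take a colorful layout $Y$ and an optimal run of each $x_i$ on it. Set $\lambda(h,\mu)=1$ for the states and moves that they use, and $\lambda(h,\mu)=0$ otherwise. This solution satisfies \eqref{eq:lp1}--\eqref{eq:lp3} and has value $\sval(Y)$, which proves the first assertion.

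Step~3 of Procedure~\ref{alg:colored} produces a layout together with a run of each $x_i$. By \eqref{eq:lp1} and~\eqref{eq:lp2}, it uses each pair $(h,\mu)$ with probability $\lambda(h,\mu)$. Fix a color $u$. For a state $h$ that is reached, consider the on-leaves of color $u$ that Step~3 produces in the subtree of $h$. Let $X_h$ be their number, $\mathsf S_h$ the sum of their weights, and $\mathsf M_h$ their largest weight ($0$ if there are none). Let $\omega_h$ be the fraction of the $K$ runs that have an alive copy of color $u$ at $h$. We show by induction from the leaves that, conditioned on reaching $h$,
\begin{equation}\label{eq:induct}
\E[\mathsf S_h-\mathsf M_h]\le\tfrac14\,\E[\omega_hX_h-\mathsf S_h].
\end{equation}

At a leaf state both sides are zero. At any other state, condition on the move, and index the two children by $1$ and $2$. Since $x_i$ is colorful, all the copies of color $u$ that are alive in its run have the same $\pi_{x_i}$-value. They therefore survive in at most one child, and so
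\[
\omega_1+\omega_2\le\omega_h .
\]
Put $\rho_1=\E X_1$ and $\rho_2=\E X_2$. Constraint~\eqref{eq:lp3} says that $\rho_1+\rho_2\le1$, and hence $\rho_1\rho_2\le(\rho_1+\rho_2)/4$. We also have $\min(\mathsf M_1,\mathsf M_2)\le\min(\omega_1,\omega_2)X_1X_2$, and the two subtrees are independent. Consequently,
\[
\E\min(\mathsf M_1,\mathsf M_2)\le\min(\omega_1,\omega_2)\,\rho_1\rho_2\le\tfrac14(\omega_2\rho_1+\omega_1\rho_2).
\]
Now $\mathsf S_h-\mathsf M_h=(\mathsf S_1-\mathsf M_1)+(\mathsf S_2-\mathsf M_2)+\min(\mathsf M_1,\mathsf M_2)$. By the induction hypothesis,
\[
\E[\mathsf S_h-\mathsf M_h]\le\tfrac14\big((\omega_1+\omega_2)(\rho_1+\rho_2)-\E\mathsf S_h\big)\le\tfrac14\,\E[\omega_hX_h-\mathsf S_h].
\]
Averaging over the move proves~\eqref{eq:induct}.

At the root, $\omega_{h_0}\E X_{h_0}\le1$, so \eqref{eq:induct} gives $1-\E\mathsf M_{h_0}\le\frac54(1-\E\mathsf S_{h_0})$. Sum this over the $n$ colors. The terms $\E\mathsf S_{h_0}$ add up to $\LP$. The terms $\mathsf M_{h_0}$ add up to the average score of the $K$ runs on $\tilde Y$, which is at most $\sval(\tilde Y)$.
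\end{proof}

\paragraph*{Proof of Theorem~\ref{thm:colored}.}
Given the references, let $Y^*$ be a colorful layout that maximizes $\E_x\val_x(Y)$. It does not depend on the sample. So Lemmas~\ref{lem:round} and~\ref{lem:exists} give $\E[\LP]\ge\E[\sval(Y^*)]\ge n-\cost(z)-3n/k$. For the output $y=\str(\tilde Y)$, we conclude that
\begin{align*}
\E[\cost(y)]&\le n-\E\big[\E_x\val_x(\tilde Y)\big]&&\text{by \eqref{eq:sound}}\\
&\le n-\E\big[\sval(\tilde Y)\big]+n/k&&\text{by Lemma~\ref{lem:sample}}\\
&\le\tfrac54\big(\cost(z)+3n/k\big)+n/k&&\text{by Lemma~\ref{lem:round}},
\end{align*}
which is at most $\frac54\cost(z)+5n/k$.\qed

\section{The General Case}\label{sec:general}

We now prove Theorem~\ref{thm:main}. Let $S$ be a list of $m$ permutations of $[n]$, let $D=\opt/m$, and set $\gamma=(\epsilon/360)^2$. Again we first describe the algorithm, which does not need to know $D$.

\paragraph*{Anchors.}
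Find the input $x_0$ with the least total distance to $S$. By the triangle inequality, $\E_xd(x,x_0)\le2D$. Rename the symbols so that $x_0$ is the identity. For each $x\in S$, fix a longest increasing subsequence, and let $J_x$ be the set of symbols outside it. Then $\E_x|J_x|\le2D$.

Call a symbol \emph{firm} in $x$ if, in every (contiguous) substring of $x$ that contains it, at most a $\gamma$ fraction of the symbols belong to $J_x$. Firm symbols are not in $J_x$, so they appear in $x$ in increasing order.

Recall that every finite family of intervals has a subfamily with the same union that covers each point at most twice. Applied to the substrings that violate the condition above, this shows that at most $2|J_x|/\gamma$ symbols are not firm in $x$. So the numbers $f_a=\Pr_x[a\text{ is not firm in }x]$ satisfy $\sum_af_a\le4D/\gamma$.

Among the values $\delta=\gamma2^{-j}$ with $0\le j<\lceil8/\gamma^2\rceil$, choose one that minimizes $\delta\cdot|\{a:f_a>\delta\}|$. Call the symbols in $\cA=\{a:f_a\le\delta\}$ \emph{anchors}, and those in $\cF=[n]\setminus\cA$ \emph{free}. The sum of $\delta\cdot|\{a:f_a>\delta\}|$ over all the candidate values is at most $2\sum_af_a\le8D/\gamma$. Hence the chosen value satisfies
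\begin{equation}\label{eq:free}
\delta\,|\cF|\le\gamma D .
\end{equation}

\paragraph*{The colored instance.}
Add sentinels $0$ and $n+1$, which by convention stand at the two ends of every permutation and are always firm. A \emph{gap} is a pair $(a,a')$ of consecutive elements of $\cA\cup\{0,n+1\}$. A free symbol \emph{lies in} this gap in $x$ if both $a$ and $a'$ are firm in $x$ and the symbol is between them in $x$. In a given $x$, a symbol lies in at most one gap.

The letters of the colored instance are the pairs $(u,g)$ with $u\in\cF$ and $g$ a gap, and the color of $(u,g)$ is $u$. For each $x\in S$, form the colorful string $\hat x$ by listing, in the order of $x$, the free symbols that lie in a gap, each paired with its gap. This instance has $|\cF|$ colors, and its objective is $\cost(\hat y)=|\cF|-\E_x\lcs(\hat x,\hat y)$.

\begin{algorithm}
\caption{\textsc{UlamMedian}$(S,\epsilon)$}\label{alg:ulam}
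\begin{algorithmic}[1]
\STATE Compute $\delta$, the anchors, and the strings $\hat x$ for $x\in S$.
\STATE $\hat y\gets\textsc{ColoredMedian}\big((\hat x)_{x\in S},\lceil1/\delta\rceil\big)$, or the empty string if $\cF=\emptyset$.
\STATE Write the anchors in increasing order. Into each gap $g$, insert the symbols $u$ for which $(u,g)$ occurs in $\hat y$, in the order of $\hat y$.
\RETURN the permutation $y$ obtained by appending the missing symbols.
\end{algorithmic}
\end{algorithm}

\paragraph*{Running time analysis.}
Finding $x_0$ takes time $O(m^2n\log n)$, and the rest of Step~1 takes time $O(mn^3)$. Since $\delta\ge\gamma2^{-8/\gamma^2}$, the parameter in Step~2 is bounded by a function of $\epsilon$. So Procedure~\ref{alg:ulam} runs in time $O(m^2n\log n+mn^c)$, where $c$ depends only on $\epsilon$.

\medskip
For the analysis, let $\alpha_x$ be the largest size of a set of anchors that is increasing in $x$ and contains all the anchors that are firm in $x$. Take such a set, and add to it the symbols of a common subsequence of $\hat x$ and $\hat y$. For each added symbol, each end of its gap is in the set or is a sentinel, and the symbol is between these ends in both $x$ and $y$. Added symbols with the same gap have the same order in $x$ and $y$. So we obtain a common subsequence of $x$ and $y$, and therefore
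\begin{equation}\label{eq:decode}
\E_xd(x,y)\le\big(|\cA|-\E_x\alpha_x\big)+\cost(\hat y).
\end{equation}

We compare the two terms with an optimal median $z$. For each $x\in S$, let $I_x$ be the set of symbols outside a fixed longest common subsequence of $x$ and $z$. Let $p_a=\Pr_x[a\in I_x]$, so that $\sum_ap_a=\E_x|I_x|=D$. Both comparisons rest on the following claim.

\begin{claim}\label{clm:cover}
Let $X\subseteq J_x$ and $W\subseteq[n]$. Suppose that each $u\in X$ belongs to a substring of $x$ that contains a firm symbol of $[n]$ and whose symbols outside $J_x$ all belong to $W$. Then $|X|\le4\gamma|W|$.
\end{claim}
\begin{proof}
Each such substring $P$ has $|P\cap J_x|\le\gamma|P|\le2\gamma|P\setminus J_x|\le2\gamma|P\cap W|$. Sum this over a subfamily that has the same union and covers each symbol at most twice.
\end{proof}

\subsection{The cost of the anchors}

\begin{lemma}\label{lem:anchors}
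$|\cA|-\E_x\alpha_x\le\sum_{a\in\cA}p_a+34\gamma D$.
\end{lemma}
\begin{proof}
Let $\cG=\{a\in[n]:p_a+\Pr_x[a\in J_x]<1/2\}$. Then $n-|\cG|\le2(D+2D)=6D$. For any two symbols of $\cG$, there is an input $x$ for which neither is in $I_x\cup J_x$. Hence $\cG$ is increasing in $z$. It follows that $C_x=\cG\setminus I_x$ is increasing in $x$, and $\E_x(n-|C_x|)\le7D$.

Let $X_x$ be the set of those $u\in C_x$ that form an inversion in $x$ with some firm symbol $a$. The complement of $J_x$ is increasing in $x$ and contains $a$, so $u\in J_x$. For the same reason, every symbol outside $J_x$ in the substring with ends $u$ and $a$ also forms an inversion with $u$, and so it is not in $C_x$. Claim~\ref{clm:cover} with $W=[n]\setminus C_x$ now gives $\E_x|X_x|\le28\gamma D$.

The firm anchors, together with $(C_x\cap\cA)\setminus X_x$, form an increasing set in $x$. Each anchor is firm with probability at least $1-\delta$. Thus
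\[
\E_x\alpha_x\ge\sum_{a\in\cA\cap\cG}(1-p_a)-28\gamma D+(1-\delta)\,|\cA\setminus\cG| .
\]
The lemma follows because $\delta\,|\cA\setminus\cG|\le6\gamma D$.
\end{proof}

\subsection{The cost of the free symbols}

\begin{lemma}\label{lem:freecost}
There is a colorful string $\hat z$ with $\cost(\hat z)\le\sum_{u\in\cF}p_u+134\sqrt\gamma\,D$.
\end{lemma}
\begin{proof}
We show that the inputs in which a free symbol is aligned with $z$ mostly agree on its gap. Say that $u$ is \emph{torn} by the pair $(x,x')$ if $u\notin I_x\cup I_{x'}$ and some $a\in[n]$, firm in both $x$ and $x'$, comes after $u$ in $x$ and before $u$ in $x'$. Let $b_u$ be the probability of this event for independent uniform $x,x'\in S$. We first prove that
\begin{equation}\label{eq:torn}
\sum_ub_u\le32\gamma D .
\end{equation}
Let $u$ be torn, with witness $a$. Since $x$ and $x'$ disagree on the order of $u$ and $a$, and $a\notin J_x\cup J_{x'}$, we have $u\in J_x\cup J_{x'}$. Suppose that $u\in J_x$, and let $v\notin J_x$ be in the substring of $x$ from $u$ to $a$. Then $v\le a$, and $v$ comes after $u$ in $x$. If also $v\notin J_{x'}$, then $v$ is no later than $a$ in $x'$, and hence comes before $u$ there. In that case $x$ and $x'$ disagree on the order of $u$ and $v$, which forces $v\in I_x\cup I_{x'}$. So Claim~\ref{clm:cover} applies with $W=J_{x'}\cup I_x\cup I_{x'}$, whose expected size is at most $4D$. The expected number of torn symbols in $J_x$ is therefore at most $16\gamma D$. The case $u\in J_{x'}$ is symmetric, using the substring of $x'$ from $a$ to $u$. This proves~\eqref{eq:torn}.

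Next we assign a gap $g_u$ to every free symbol $u$, and bound
\[
e_u:=\Pr_x[\,u\notin I_x\text{ and $u$ does not lie in $g_u$ in }x\,].
\]

\noindent\textbf{Case 1: $1-p_u<2\sqrt\gamma$.}
Choose $g_u$ arbitrarily, so that $e_u<2\sqrt\gamma$. These symbols have $p_u>1/2$, so there are at most $2D$ of them.

\medskip\noindent\textbf{Case 2: $1-p_u\ge2\sqrt\gamma$.}
For $a\in\cA\cup\{0,n+1\}$, let $\beta^-(a)$ be the probability that $u\notin I_x$, that $a$ is firm in $x$, and that $u$ comes before $a$ in $x$. Define $\beta^+(a)$ in the same way, with $u$ after $a$. Every anchor $a$ satisfies
\[
\beta^-(a)\,\beta^+(a)\le b_u\qquad\text{and}\qquad\beta^-(a)+\beta^+(a)\ge1-p_u-\delta\ge\sqrt\gamma .
\]
So the smaller of the two numbers is at most $t_u:=2b_u/\sqrt\gamma$. Moreover, $\beta^-(0)=\beta^+(n+1)=0$. Let $a'$ be the least element of $\cA\cup\{n+1\}$ with $\beta^+(a')\le t_u$, and let $a$ be its predecessor in $\cA\cup\{0\}$. Then $\beta^-(a)\le t_u$. Put $g_u=(a,a')$. If $u$ does not lie in this gap, then $a$ or $a'$ is not firm, or both are firm and $u$ is before $a$ or after $a'$. Hence $e_u\le2\delta+2t_u$.

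\medskip
Let $\hat z$ list the letters $(u,g_u)$, for $u\in\cF$, in the order of $z$. For each $x$, the free symbols $u\notin I_x$ that lie in $g_u$ give a common subsequence of $\hat x$ and $\hat z$. By \eqref{eq:free} and~\eqref{eq:torn},
\[
\cost(\hat z)-\sum_{u\in\cF}p_u\le\sum_{u\in\cF}e_u\le4\sqrt\gamma\,D+2\gamma D+128\sqrt\gamma\,D\le134\sqrt\gamma\,D .\qedhere
\]
\end{proof}

\paragraph*{Proof of Theorem~\ref{thm:main}.}
By Theorem~\ref{thm:colored} and~\eqref{eq:free}, the string $\hat y$ in Procedure~\ref{alg:ulam} satisfies
\[
\E[\cost(\hat y)]\le\tfrac54\cost(\hat z)+5\delta|\cF|\le\tfrac54\cost(\hat z)+5\gamma D .
\]
Substituting this and Lemmas~\ref{lem:anchors} and~\ref{lem:freecost} into~\eqref{eq:decode}, we get
\begin{align*}
\E\big[\E_xd(x,y)\big]&\le\sum_{a\in\cA}p_a+\frac54\sum_{u\in\cF}p_u+\Big(39\gamma+\frac54\cdot134\sqrt\gamma\Big)D\\
&\le\Big(\frac54+180\sqrt\gamma\Big)D=\Big(\frac54+\frac\epsilon2\Big)D .
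\end{align*}
By Markov's inequality, $y$ is a $(5/4+\epsilon)$-approximate median with probability at least $\epsilon/5$. Run Procedure~\ref{alg:ulam} independently $\lceil(5/\epsilon)\ln(n+1)\rceil$ times, and return the output with the least total distance to $S$. The failure probability is at most $1/n$. Since $x_0$ is computed only once, the running time is as stated.\qed

\end{document}
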